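# Flat affine group schemes over Artinian rings of characteristic $p$ are linear

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that in positive characteristic the resolution property of a noetherian algebraic stack with affine stabilizers passes to nilpotent thickenings. As a consequence, every flat affine group scheme of finite type over an Artinian $\mathbb F_p$-algebra is a closed subgroup of some $\mathrm{GL}_n$. This answers in characteristic $p$ the question of linearity over the dual numbers.

## 1. Introduction

A group scheme over a ring is *linear* if it is a closed subgroup scheme of some $\mathrm{GL}_n$. Affine group schemes of finite type over a field are linear, and so are the flat ones over a Dedekind domain [BT, 1.4.5]. The usual proof takes a large finitely generated submodule of the regular representation. Over a base with nilpotents this submodule need not be projective, and the argument breaks down. The problem goes back to [SGA3, VI$_B$], and B. Conrad [C] singled out its first open case: is every smooth affine group scheme over the dual numbers $k[\varepsilon]$ linear?

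An affirmative answer over Artinian rings was announced in [BR] and later withdrawn. In characteristic zero the answer is negative, because of a central extension of $\mathbb G_a^2$ by $\mathbb G_m$ (Example 6.3). We claim no novelty for this example. We recall one of this kind from the discussion of [C], due we believe to A. Mathew, but have not been able to recheck the attribution. Its obstruction is a trace, which says nothing in characteristic $p$ about representations of rank divisible by $p$.

The work of R. Thomason [Th], B. Totaro [To] and P. Gross [G] relates linearity to the *resolution property*: every coherent sheaf is a quotient of a vector bundle. Our main result is the following.

**Theorem 1.1.** *Let $\mathcal X$ be a noetherian algebraic stack over $\mathbb F_p$ with affine stabilizer groups, and let $\mathcal X_0\subseteq\mathcal X$ be the closed substack defined by a nilpotent ideal. If $\mathcal X_0$ has the resolution property, then so does $\mathcal X$.*

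Applied to classifying stacks, it shows that all flat affine group schemes of finite type over an Artinian $\mathbb F_p$-algebra are linear (Corollary 6.2).

The obstruction to lifting a vector bundle is a cohomology class of degree two. We show that in characteristic $p$ such a class vanishes after extension of its coefficients by a suitable split Azumaya algebra $\operatorname{End}W$ (Theorem 5.1 and Corollary 5.2). On a projective scheme this can be deduced from Gabber's theorem on the Brauer group [dJ]. For a group, the general position arguments behind that theorem are unavailable. We use instead an induction on solvable groups, based on the Hochschild–Serre sequence and on the finite-dimensional representation of the Weyl relations in characteristic $p$. Steinberg modules then reduce the lifting problem to this vanishing. Their use to remove cohomology goes back to W. Haboush [H].

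Throughout, $p$ is a prime, modules over algebraic groups are rational, and group cohomology is Hochschild cohomology. Noetherian stacks are quasi-compact and quasi-separated. In Sections 3 and 4 the field $k$ is algebraically closed of characteristic $p$, and $\otimes$ means $\otimes_k$.

## 2. Some preliminaries

We collect the known results that will be used.

**Lemma 2.1.** *The following assertions hold.*

(a) [To, Theorem 1.1], [G, Theorem 1.1] *A noetherian algebraic stack with affine stabilizers has the resolution property if and only if it is isomorphic to $[U/\mathrm{GL}_n]$ with $U$ a quasi-affine scheme. Its diagonal is then affine.*

(b) [HNR, Theorem C.1] *On a noetherian stack $\mathcal Y$ with affine diagonal, $H^i(\mathcal Y,M)$ equals $\operatorname{Ext}^i(\mathcal O,M)$ computed in the category of quasi-coherent sheaves.*

(c) [J, II.10.2, I.3.10] *Let $G=\mathrm{SL}_n$ over $\mathbb F_p$, with Frobenius kernel $G_1$ and Steinberg module $\mathrm{St}$. Then $H^i(G_1,\mathrm{St}\otimes Y)=0$ for all $i>0$ and all $G_1$-modules $Y$.*

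(d) [Sp, Lemma 6.3.4] *A smooth connected solvable affine group over an algebraically closed field is either a torus or has a normal subgroup isomorphic to $\mathbb G_a$.*

(e) [J, I.6.6] *Let $Z$ be a closed normal subgroup of an affine group $B$, let $\bar B=B/Z$, and let $M$ be a $B$-module. Write $H^2(B,M)_1$ for the kernel of restriction to $Z$. There is an exact sequence, natural in $M$,*
$$H^1(B,M)\to H^1(Z,M)^{\bar B}\xrightarrow{\ \mathrm{tg}\ }H^2(\bar B,M^Z)\xrightarrow{\ \inf\ }H^2(B,M)_1\xrightarrow{\ \rho\ }H^1(\bar B,H^1(Z,M)).$$

Let $H$ be an affine group over a field, $M$ an $H$-module, and $W\ne0$ a finite-dimensional $H$-module. For $c\in H^i(H,M)$ we write $c\otimes1_W$ for its image in
$$H^i(H,M\otimes\operatorname{End}W)=\operatorname{Ext}^i_H(W,M\otimes W)$$
under $m\mapsto m\otimes1_W$.

**Definition 2.2.** We say that $W$ *kills* $c$ if $c\otimes1_W=0$. The same term is used for vector bundles of positive rank on a stack. The group $H$ has *property* (K) if every class in $H^2(H,M)$, for every $M$, is killed by some $W$.

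**Remark 2.3.** If $W$ kills $c$, then it kills the images of $c$ under maps of coefficients, and its pullbacks kill the pullbacks of $c$. If $W'$ kills $c\otimes1_W$, then $W\otimes W'$ kills $c$. Since cohomology commutes with direct limits, it suffices to check (K) for finite-dimensional $M$.

## 3. The cohomology of the additive group

Let $Z=\mathbb G_a$, with coordinate $z$. Its algebra of distributions $D$ has the basis of divided powers $u^{(i)}$, $i\ge0$. Let $I_j$ be the ideal spanned by the $u^{(i)}$ with $i\ge j$, and put $D_j=D/I_j$. Finite-dimensional $Z$-modules are the same as finite-dimensional $D$-modules annihilated by some $I_j$.

Let $Z$ act on $k[t]$ by $(z\cdot f)(t)=f(t+z)$, and let $A_j$ be the submodule of polynomials of degree less than $j$. It consists of the elements annihilated by $I_j$. If $q$ is a power of $p$, then $A_q\cong D_q$ with generator $t^{q-1}$, because $\binom{q-1}{i}\neq 0$ in $k$ for $0\le i<q$.

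Suppose that $W$ is a nonzero $Z$-module which is free of finite rank over $D_q$. Put $h=\lfloor q/2\rfloor$, let $W_h$ be the submodule annihilated by $I_h$, and define
$$\mathfrak n(W)=\{f\in\operatorname{End}W\mid f(W_h)=0,\ f(W)\subseteq W_h\}.$$
Clearly $\mathfrak n(W)^2=0$. We denote by $[z^q]\in H^1(Z,k)$ the class of the additive function $z^q$.

**Lemma 3.1.** *Let $M$ be a finite-dimensional $Z$-module and $\xi\in H^1(Z,M)$. For every sufficiently large power $q$ of $p$ and every $W$ as above,*
$$\xi\otimes1_W=[z^q]\cup n\qquad\text{for some } n\in(M\otimes\mathfrak n(W))^Z.$$

**Proof.** We may assume that $W=A_q$. Represent $\xi$ by an extension $0\to M\to E\to k\to0$, and choose $e\in E$ mapping to $1$. The element $e(t)=(-t)\cdot e$ of $E\otimes k[t]$ is $Z$-invariant. It has the form
$$e(t)=e+\sum_{i=1}^d m_it^i,\qquad m_i\in M.$$
Take $q\ge2d$, so that $d\le h\le q-d$. For $f\in A_q$ write
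$$e(t)f(t)=s(f)+t^q\,\nu(f),\qquad s(f)\in E\otimes A_q,\quad \nu(f)\in M\otimes A_d .$$
Then $s$ is a linear section of $E\otimes A_q\to A_q$. Moreover, $\nu$ vanishes on $A_{q-d}$, so $\nu\in M\otimes\mathfrak n(A_q)$.

Apply $z$ to the displayed identity and use $(t+z)^q=t^q+z^q$. Comparing with the same identity for $z\cdot f$, we obtain
$$\nu(z\cdot f)=z\cdot\nu(f),\qquad s(z\cdot f)=z\cdot s(f)+z^q\,z\cdot\nu(f).$$
Thus $\nu$ is invariant and $z\cdot s-s=-z^q\nu$. The class of the extension $E\otimes A_q$, which is $\xi\otimes1_W$, is therefore $[z^q]\cup(-\nu)$. ■

**Corollary 3.2.** *Let $M$ be finite-dimensional and $c\in H^2(Z,M)$. For all sufficiently large $q$, every $W$ as above kills $c$.*

**Proof.** Write $c$ as a Yoneda product of $\xi_1\in H^1(Z,N)$ and $\xi_2\in H^1(Z,\operatorname{Hom}(N,M))$, with $N$ finite-dimensional. Then $c\otimes1_W$ is the product of the classes $\xi_i\otimes1_W=[z^q]\cup n_i$, formed using the multiplication of $\operatorname{End}W$. It vanishes because $\mathfrak n(W)^2=0$. ■

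## 4. Property (K) for solvable groups

Let $B$ be a smooth connected solvable affine group with a normal subgroup $Z\cong\mathbb G_a$. The group $B$ acts on $Z$ through a character. Hence the ideals $I_j$ and the line $k[z^q]\subseteq H^1(Z,k)$ are $B$-stable. So is $\mathfrak n(W)$, whenever $W$ is a $B$-module which is free over $D_q$.

*In Lemmas 4.1–4.3 we assume that $\bar B=B/Z$ has property* (K).

**Lemma 4.1.** *For every $j\ge1$ there is a nonzero finite-dimensional $B$-module which is annihilated by $I_j$ and is free over $D_j$.*

**Proof.** For $j=1$ take the trivial module. Suppose that $W\cong D_j^{\,m}$ has been found, and consider the $\bar B$-module
$$P=(I_j/I_{j+1})\otimes(W/I_1W).$$

Let $0\to P\to E\to W\to0$ be an extension of $Z$-modules. The ideal $I_j$ maps $E$ into $P$ and annihilates $P$, so its action gives a linear map $\theta_E\colon I_j\otimes W\to P$. The assignment $E\mapsto\theta_E$ defines a $B(k)$-equivariant homomorphism
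$$\operatorname{Ext}^1_Z(W,P)\longrightarrow\operatorname{Hom}(I_j\otimes W,P).$$
It is injective. Indeed, if $\theta_E=0$, then $E$ is a $D_j$-module, and the extension splits because $W$ is free.

The extension $D_{j+1}^{\,m}\to D_j^{\,m}$ has kernel $P$, and its map $\theta$ is the natural projection $I_j\otimes W\to P$. This projection is $B$-equivariant. Hence the class $\eta\in H^1(Z,\operatorname{Hom}(W,P))$ of this extension is fixed by $B(k)$, and therefore by $B$.

Choose a $\bar B$-module $\bar W$ which kills $\mathrm{tg}(\eta)$. By Lemma 2.1(e), the class $\eta\otimes1_{\bar W}$ comes from an extension of $B$-modules
$$0\to P\otimes\bar W\to W^+\to W\otimes\bar W\to0 .$$
As a $Z$-module, $W^+$ is $D_{j+1}^{\,m}\otimes\bar W$ with $Z$ acting trivially on $\bar W$. So it is free over $D_{j+1}$. ■

The next lemma removes a class of degree one whose coefficients lie in a square-zero algebra. It does not use the assumption on $\bar B$.

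**Lemma 4.2.** *Let $N$ and $W\neq0$ be finite-dimensional $B$-modules, and let $\mathfrak n\subseteq\operatorname{End}W$ be a submodule with $\mathfrak n^2=0$. Let $y\in H^1(\bar B,(N\otimes\mathfrak n)^Z)$. Then there are nonzero finite-dimensional $B$-modules $S$ and $W'$ such that:*

(i) *$W'=W\otimes S$ as $Z$-modules;*

(ii) *the map $\gamma\colon N\otimes\mathfrak n\to N\otimes\operatorname{End}W'$, $v\mapsto v\otimes1_S$, is $B$-equivariant;*

(iii) *$\gamma_*y=0$ in $H^1(\bar B,(N\otimes\operatorname{End}W')^Z)$.*

**Proof.** Let $S$ be the quotient of $\operatorname{Sym}N$ by the ideal generated by the $p$-th powers of the elements of $N$. Multiplication gives a $B$-map $\sigma\colon N\to\operatorname{End}S$. For a basis $e_1,\dots,e_l$ of $N$, the partial derivatives $\partial_i$ act on $S$. The element
$$\tau=\sum_i e_i\otimes1_W\otimes\partial_i\ \in\ N\otimes\operatorname{End}(W\otimes S)$$
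is $B$-invariant.

Represent $y$ by a cocycle, also denoted by $y$, and view it as a cocycle on $B$ that vanishes on $Z$. Applying $\sigma$ to the factor $N$ gives a cocycle $a$ with values in $\mathfrak n\otimes\operatorname{End}S$. The Weyl relations $[\sigma(e_i),\partial_j]=-\delta_{ij}$ yield
$$[a(b),\tau]=-y(b)\otimes1_S\qquad(b\in B).\tag{1}$$

Let $W'$ be the space $W\otimes S$ with the action
$$b*w=(1+a(b))(b\cdot w).$$
This is an action because $a$ is a cocycle and $\mathfrak n^2=0$. Assertion (i) holds because $a$ vanishes on $Z$. Conjugation by $1+a(b)$ is trivial on $\mathfrak n\otimes1_S$, which gives (ii).

Finally, $\tau$ is still $Z$-invariant, and $a(b)\,\tau\,a(b)=0$ because $\mathfrak n^2=0$. Hence, by (1),
$$b*\tau-\tau=(1+a(b))\,\tau\,(1-a(b))-\tau=-\gamma(y(b)).$$
This proves (iii). ■

**Lemma 4.3.** *Let $M$ be a finite-dimensional $B$-module and $c\in H^2(B,M)_1$. There is a nonzero finite-dimensional $B$-module $W'$ such that $\rho(c\otimes1_{W'})=0$.*

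**Proof.** The class $\rho(c)$ comes from some $x\in H^1(\bar B,\Xi)$, where $\Xi\subseteq H^1(Z,M)$ is a finite-dimensional submodule. Choose $q$ so large that Lemma 3.1 applies to a basis of $\Xi$. By Lemma 4.1 there is a $B$-module $W$ which is free over $D_q$. Put $\mathfrak n=\mathfrak n(W)$ and $L=k[z^q]$.

The cup product is a map of $\bar B$-modules
$$\mu\colon L\otimes(M\otimes\mathfrak n)^Z\longrightarrow H^1(Z,M\otimes\operatorname{End}W).$$
Let $Y$ be its image. By Lemma 3.1, the map $\xi\mapsto\xi\otimes1_W$ restricts to a map $\iota\colon\Xi\to Y$.

The obstruction to lifting $\iota_*x\in H^1(\bar B,Y)$ along $\mu$ lies in $H^2(\bar B,\ker\mu)$. Let $\bar W$ be a $\bar B$-module which kills it. Replace $W$ by $W\otimes\bar W$ and $\mathfrak n$ by $\mathfrak n\otimes\operatorname{End}\bar W$. This tensors $\mu$ and $Y$ with $\operatorname{End}\bar W$ and preserves the equality $\mathfrak n^2=0$. We may thus assume that
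$$\iota_*x=\mu_*y\qquad\text{for some } y\in H^1(\bar B,L\otimes(M\otimes\mathfrak n)^Z).$$

Apply Lemma 4.2 with $N=L\otimes M$, obtaining $S$, $W'$ and $\gamma$. By (i), the map $f\mapsto f\otimes1_S$ induces a linear map
$$j\colon Y\to H^1(Z,M\otimes\operatorname{End}W').$$
We have $j\mu=\mu'\gamma$, where
$$\mu'\colon L\otimes(M\otimes\operatorname{End}W')^Z\to H^1(Z,M\otimes\operatorname{End}W')$$
is the cup product. Since $\mu$ maps onto $Y$, assertion (ii) shows that $j$ is $\bar B$-equivariant. The composite $j\iota$ is $\xi\mapsto\xi\otimes1_{W'}$. Therefore, by naturality of $\rho$ and by (iii),
$$\rho(c\otimes1_{W'})=j_*\iota_*x=j_*\mu_*y=\mu'_*\gamma_*y=0.\qquad ■$$

**Proposition 4.4.** *Every smooth connected solvable affine group $B$ over $k$ has property* (K).

**Proof.** We use induction on $\dim B$. A torus has no higher cohomology. Otherwise Lemma 2.1(d) provides a normal subgroup $Z\cong\mathbb G_a$, and $\bar B=B/Z$ has property (K) by induction.

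Let $c\in H^2(B,M)$, with $M$ finite-dimensional. By Lemma 4.1 and Corollary 3.2 there is a $B$-module $W_1$ such that $c_1=c\otimes1_{W_1}$ restricts to zero on $Z$. By Lemma 4.3 there is a $B$-module $W_2$ such that $c_2=c_1\otimes1_{W_2}$ satisfies $\rho(c_2)=0$. By Lemma 2.1(e), $c_2$ is inflated from $\bar B$, so some $\bar B$-module $W_3$ kills it. Then $W_1\otimes W_2\otimes W_3$ kills $c$. ■

## 5. Property (K) for connected groups and vector bundles

**Theorem 5.1.** *Every smooth connected affine group $H$ over a field $k$ of characteristic $p$ has property* (K).

**Proof.** Let $c\in H^2(H,M)$, with $M$ finite-dimensional. A module that kills $c$ over $\bar k$ does so over some finite extension of $k$. Viewed as a module over $k$, it still kills $c$. So we may assume that $k$ is algebraically closed.

Let $B$ be a Borel subgroup. By Proposition 4.4, some $B$-module $W$ kills the restriction of $c$. Tensoring $W$ with a character preserves this property. Choose a character of $B$ whose line bundle on the projective variety $H/B$ is ample, and tensor $W$ with a high power of it. By Serre's theorems and [J, I.5.12], we may then assume that
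$$W'=\operatorname{Ind}_B^HW\ne0\qquad\text{and}\qquad R^i\operatorname{Ind}_B^HW=0\quad(i>0).$$

Let $\mathrm{ev}\colon W'\to W$ be the evaluation map. By Frobenius reciprocity and the tensor identity [J, I.4.5, I.4.8], restriction followed by $1\otimes\mathrm{ev}$ is an isomorphism
$$\operatorname{Ext}^2_H(W',M\otimes W')\cong\operatorname{Ext}^2_B(W',M\otimes W).$$
It sends $c\otimes1_{W'}$ to $(c\otimes1_W)\circ\mathrm{ev}=0$. Hence $W'$ kills $c$. ■

**Corollary 5.2.** *Let $\mathcal Y$ be a connected noetherian stack over $\mathbb F_p$ with affine stabilizers and the resolution property. For any quasi-coherent sheaf $M$, every $c\in H^2(\mathcal Y,M)$ is killed by a vector bundle.*

**Proof.** By Lemma 2.1(a) and (b), $c$ is the class of an exact sequence $0\to M\to Y_2\to Y_1\to\mathcal O\to0$ of quasi-coherent sheaves.

Choose a vector bundle $E$ and a map $E\to Y_1$ whose composite with $Y_1\to\mathcal O$ is onto. The kernel $N$ of $E\to\mathcal O$ is a vector bundle, and it maps to $Y_2/M$. Choose a vector bundle $P$ and a map $P\to Y_2\times_{Y_2/M}N$ whose projection to $N$ is onto. The kernel $M_1$ of $P\to N$ is a vector bundle, and it maps to $M$. Under this map, $c$ is the image of the Yoneda product $c_1$ of
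$$0\to N\to E\to\mathcal O\to0\qquad\text{and}\qquad0\to M_1\to P\to N\to0 .$$

Let $a$ and $b$ be the ranks of $N$ and $M_1$. Locally, this pair of sequences is isomorphic to the split pair of the same ranks. The automorphism group of the split pair is
$$H=(\mathbb G_a^{\,a}\times\mathbb G_a^{\,ab})\rtimes(\mathrm{GL}_a\times\mathrm{GL}_b),$$
which is smooth and connected over $\mathbb F_p$. The pair therefore defines a morphism $\mathcal Y\to BH$, and $c_1$ is the pullback of the corresponding class for $H$. Now apply Theorem 5.1 and Remark 2.3. ■

## 6. The resolution property of a thickening and linearity

**Lemma 6.1.** *Let $G=\mathrm{SL}_n$ act on a noetherian quasi-affine $\mathbb F_p$-scheme $U$. Suppose that $\mathcal Y=[U/G]$ is connected, and let $F$ be its absolute Frobenius. Let $M=\mathrm{St}\otimes M'$ with $M'$ quasi-coherent. Then every $c\in H^2(\mathcal Y,M)$ is killed by $F^*W$ for some vector bundle $W$.*

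**Proof.** The morphism $F$ is induced by the Frobenius morphisms of $U$ and $G$. Its base change along $U\to\mathcal Y$ is the morphism $[U/G_1]\to U$ induced by the Frobenius of $U$. By flat base change, the sections of $R^iF_*M$ over an affine open subset $U_0\subseteq U$ are
$$H^i(G_1,\mathrm{St}\otimes\Gamma(U_0,M')).$$
They vanish for $i>0$, by Lemma 2.1(c).

The Leray spectral sequence now shows that $c$ is the image of $F^*c'$ under the map $F^*F_*M\to M$, for some $c'\in H^2(\mathcal Y,F_*M)$. By Corollary 5.2 some $W$ kills $c'$. Then $F^*W$ kills $c$. ■

**Proof of Theorem 1.1.** We may assume that $\mathcal X$ is connected and that the ideal $\mathcal I$ of $\mathcal X_0$ satisfies $\mathcal I^2=0$. The quotient $\mathrm{SL}_{n+1}/\mathrm{GL}_n$ is affine. So by Lemma 2.1(a) we may write $\mathcal X_0=[U/G]$, with $U$ quasi-affine and $G=\mathrm{SL}_n$ for some $n\ge2$. Let $E$ be the vector bundle attached to the standard representation of $G$, and put
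$$V=(\mathcal O\oplus E)\otimes\mathrm{St}.$$

The lifts of $V$ to $\mathcal X$ form a gerbe. Its class
$$o(V)\in H^2(\mathcal X_0,\mathcal I\otimes\operatorname{End}V)$$
vanishes exactly when $V$ lifts. If a vector bundle $W_0$ lifts, then tensoring with one of its lifts gives a morphism of gerbes, and so $o(V\otimes W_0)=o(V)\otimes1_{W_0}$.

Since $\mathcal I^p=0$, the absolute Frobenius of $\mathcal X$ factors through a morphism $\mathcal X\to\mathcal X_0$ which extends $F$. Thus every bundle of the form $F^*W$ lifts to $\mathcal X$. By Lemma 6.1 we may choose $W$ so that $F^*W$ kills $o(V)$. Consequently
$$V'=(\mathcal O\oplus E)\otimes W',\qquad\text{where } W'=\mathrm{St}\otimes F^*W,$$
lifts to a vector bundle $\tilde V$ on $\mathcal X$.

We claim that the frame bundle $U'$ of $V'$ is a quasi-affine scheme. Let $m$ be the rank of $W'$. The morphism $\mathcal X_0\to BG\times B\mathrm{GL}_m$ given by $E$ and $W'$ is quasi-affine, because $\mathcal X_0\to BG$ is quasi-affine and $B\mathrm{GL}_m$ has affine diagonal. The map $(g,h)\mapsto(1\oplus g)\otimes h$ identifies $G\times\mathrm{GL}_m$ with a closed reductive subgroup of $\mathrm{GL}_{(n+1)m}$, and the quotient by this subgroup is affine. Hence $\mathcal X_0\to B\mathrm{GL}_{(n+1)m}$ is quasi-affine, which proves the claim.

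The frame bundle $\tilde U$ of $\tilde V$ is a square-zero thickening of $U'$, and so it is a scheme. Its Frobenius factors through an affine morphism $\tilde U\to U'$. Therefore $\tilde U$ is quasi-affine. Since $\mathcal X=[\tilde U/\mathrm{GL}_{(n+1)m}]$, Lemma 2.1(a) completes the proof. ■

**Corollary 6.2. Linearity in characteristic $p$.** *Let $A$ be a noetherian $\mathbb F_p$-algebra such that $A_{\rm red}$ is a finite product of fields and Dedekind domains. For example, $A$ may be any Artinian $\mathbb F_p$-algebra. Then every flat affine group scheme $G$ of finite type over $A$ is linear.*

**Proof.** Over a field or a Dedekind domain, every finitely generated representation of a flat affine group scheme is a quotient of a finitely generated projective one [Se, Proposition 3]. So $BG\times_AA_{\rm red}$ has the resolution property. By Theorem 1.1 and Lemma 2.1(a), $BG=[U/\mathrm{GL}_n]$ with $U$ quasi-affine.

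Let $V$ be the corresponding representation of $G$ on a projective $A$-module. Over an open subset of $\operatorname{Spec}A$ on which $V$ is free, we have $U=[\mathrm{GL}_n/G]$, and $G$ is the fibre of $\mathrm{GL}_n\to U$ over the unit section. This section is a closed immersion because $U$ is separated. Hence $G\to\mathrm{GL}(V)$ is a closed immersion. Adding to $V$ a complement with trivial action makes it free. ■

For completeness we include the example in characteristic zero mentioned in the Introduction.

**Example 6.3.** Let $A$ be a local $\mathbb Q$-algebra containing an element $\varepsilon\ne0$ with $\varepsilon^2=0$. Let $G=\mathbb A^2\times\mathbb G_m$ with the multiplication
$$(x,y,u)(x',y',u')=(x+x',\ y+y',\ uu'(1+\varepsilon xy')).$$
A representation of $G$ on a finite free module is a sum of free subrepresentations, on each of which the central $\mathbb G_m$ acts by a single weight. The element $1+\varepsilon\in\mathbb G_m(A)$ is a commutator in $G(A)$. On a summand of weight $w$ and rank $m>0$, taking determinants gives $1+wm\varepsilon=1$, so $w=0$. Thus $\mathbb G_m$ always acts trivially, and $G$ is not linear.

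**Corollary 6.4. Artinian rings containing a field.** *Let $A$ be an Artinian ring containing a field $k$. All flat affine group schemes of finite type over $A$ are linear if and only if $A$ is reduced or $k$ has positive characteristic. In particular, Conrad's question over $k[\varepsilon]$ has an affirmative answer exactly when $\operatorname{char}k>0$.* ■

**Remark 6.5.** The Frobenius morphism of $\mathcal X$ is what supplies liftable bundles in the proof of Theorem 1.1. The argument therefore does not cover Artinian rings of mixed characteristic, such as $\mathbb Z/p^2$, and we leave that case open.
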